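\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=magenta,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
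\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Teich}{\boldsymbol{\mu}_{p-1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mat}[4]{\begin{psmallmatrix}#1&#2\\#3&#4\end{psmallmatrix}}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve with good ordinary reduction at a prime $p\ge5$. Greenberg's conjecture predicts that, after an isogeny, the $p$-adic $L$-function of $E$ is non-zero modulo $p$, and the same is expected of its Dirichlet twists. We prove this for a positive proportion of the characters modulo $DM$, where $D$ is a fixed integer prime to $p$ and $M\not\equiv1\pmod p$ is any large prime. We also prove it for $\gg X^2/(\log X)^{1/(p-1)}$ characters of conductor at most $X$ that are unramified at $p$. No hypothesis on $E[p]$ is made. The results hold on any prescribed Teichm\"uller branch, for all newforms of weight two on $\Gamma_0(N)$, and for Mazur--Tate elements at non-ordinary primes. The main ingredient is a rigidity theorem for Teichm\"uller sums along a complete bipartite graph of cusps.
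\end{abstract}
\title[The $\mu$-invariants of twisted Mazur--Tate elements]{On the vanishing of the $\mu$-invariants of twisted Mazur--Tate elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $E/\QQ$ be an elliptic curve of conductor $N$ with good ordinary reduction at a prime $p\ge5$, and let $G_n$ be the Galois group of the $n$-th layer of the cyclotomic $\Zp$-extension of $\QQ$. To a Dirichlet character $\psi$ of conductor prime to $Np$ one attaches Mazur--Tate elements $\theta_n(E,\psi)\in\overline{\QQ}_p[G_n]$ and a $p$-adic $L$-function $L_p(E,\psi)$, normalised by the N\'eron periods of $E$; see \cite{MT,MTT}.

For trivial $\psi$, Lei, Pollack and Pratap \cite{LPP} proved that $\lambda(\theta_n(E))$ is either eventually equal to $\lambda(L_p(E))$ or always equal to $p^n-1$, and they determined which case occurs. Their theorem assumes the analytic form of Greenberg's conjecture \cite[Conjecture 1.11]{Gr}, namely that $\mu(L_p(E'))=0$ for some curve $E'$ isogenous to $E$. Following Stevens \cite{St}, one expects that $E'$ may be taken to be the optimal quotient $E_1$ of $J_1(N)$, and that
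\begin{equation}\label{eq:conj}
\mu(L_p(E_1,\psi))=0
\end{equation}
for every $\psi$. This article is about \eqref{eq:conj} for fixed $E$ and $p$.

\begin{example}\label{ex:11}
Let $E=X_0(11)$ and $p=5$. Then $E_1=X_1(11)$, whose real period is five times that of $E$. If $\psi$ is even and non-trivial, then $L_p(E_1,\psi)$ is integral, so $\mu(L_p(E,\psi))\ge1$. The prediction \eqref{eq:conj} is that equality holds. The congruence between $E$ and an Eisenstein series accounts for the inequality, but does not give the equality.
\end{example}

We recall what is known. Greenberg and Vatsal \cite{GV} proved that $\mu=0$ when $E[p]$ is reducible and a parity condition holds; this condition fails in Example~\ref{ex:11}. Lin and Yin \cite{LY} have announced a proof of Greenberg's conjecture for all $E$ with $E[p]$ reducible. Geng and Zhai \cite{GZ} proved the conjecture for a fixed curve at all sufficiently large primes, by finding a non-zero sum of modular symbols of absolute value less than $p$. See Pa\c{s}ol--\c{T}urca\c{s} \cite{PT} for extensions to newforms. These arguments require $p$ to be large in terms of the form and the twist.

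For a fixed prime, the closest earlier work is that of He and Yan \cite{HY}, which follows Kim and Sun \cite{KS}. They prove the conjecture for $p=2,3$, and reduce it for $p\ge5$ to a conjecture on the joint distribution of cusps. Their unconditional theorem shows that the measure on $\Zp^\times$ attached to $E_1$ is non-zero modulo $p$. For $p\ge5$, this gives $\mu=0$ on \emph{some} Teichm\"uller branch, that is, after an unspecified further twist of conductor dividing $p$. In the horizontal direction, Ash and Stevens \cite{AS} obtained infinitely many twisted central values that are non-zero modulo $p$. For irreducible $E[p]$, Lee and Sun \cite{LS} obtained a quantitative version involving $\gg X$ of the characters of modulus at most $X$.

\subsection{Main results}
We prove \eqref{eq:conj} for a positive proportion of the twists to suitable moduli prime to $p$.

\begin{lthm}\label{thmA}
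Let $E/\QQ$ be an elliptic curve of conductor $N$ with good ordinary reduction at $p\ge5$.
\begin{itemize}[leftmargin=0.8cm]
\item[(1)] There are an integer $D$ prime to $Np$ and a constant $c>0$ such that, for every sufficiently large prime $M\not\equiv1\pmod p$, we have $\mu(L_p(E_1,\psi))=0$ for a proportion at least $c$ of the even characters $\psi$ modulo $DM$.
\item[(2)] The number of even primitive characters $\psi$, of conductor at most $X$ and prime to $Np$, such that $\mu(L_p(E_1,\psi))=0$ is
\[
\gg_{N,p}\ \frac{X^2}{(\log X)^{1/(p-1)}}\qquad\text{as }X\to\infty.
\]
\end{itemize}
For each such $\psi\ne1$, we have $\mu(\theta_n(E_1,\psi))=0$ and $\lambda(\theta_n(E_1,\psi))=\lambda(L_p(E_1,\psi))$ for $n\gg0$. The same statements hold for odd characters.
\end{lthm}

For comparison, there are $\asymp X^2$ primitive characters of conductor at most $X$. Theorem~\ref{thmA} is a special case of the following result, in which $p$ need not be ordinary. The periods are normalised as in \S\ref{ssec:symbols}.

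\begin{lthm}\label{thmB}
Let $f\in S_2(\Gamma_0(N))$ be a newform and let $p\ge5$ be a prime not dividing $N$. There is a set $\cL$ of fewer than $4p^2$ primes not dividing $Np$, depending only on $N$ and $p$, with the following property.

Fix a character $\chi$ modulo $p$, a sign $\varepsilon$ and a class $\nu\in\ZZ/2\ZZ$. Let $M>1$ be a square-free integer all of whose prime factors $q$ satisfy
\begin{equation}\label{eq:M}
q>4p,\qquad q\not\equiv1\pmod p,\qquad q\nmid N,\qquad q\notin\cL.
\end{equation}
Then, for some $\ell\in\cL$, there are at least
\[
\frac1{4p^2}\prod_{q\mid M}(q-4p)
\]
primitive characters $\psi\neq1$ of conductor dividing $\ell M$, with $\psi\chi(-1)=\varepsilon$, for which the following holds.
\begin{itemize}[leftmargin=0.8cm]
\item[(a)] If $f$ is ordinary at $p$, then $\mu(L_p(f,\psi\chi))=0$, and for $n\gg0$
\[
\mu(\theta_n(f,\psi\chi))=0\quad\text{and}\quad\lambda(\theta_n(f,\psi\chi))=\lambda(L_p(f,\psi\chi)).
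\]
\item[(b)] If $f$ is not ordinary at $p$, then $\mu(\theta_n(f,\psi\chi))=0$ for all $n\gg0$ with $n\equiv\nu\pmod2$.
\end{itemize}
As $M$ varies, we obtain $\gg_{N,p}X^2/(\log X)^{1/(p-1)}$ such characters of conductor at most $X$.
\end{lthm}

In fact we prove more than non-vanishing. The same lower bound holds for the dimension of the space spanned by the reductions of the twisted Mazur--Tate elements; see Theorem~\ref{thm:span}.

\begin{remark}
Greenberg's conjecture itself is not proved here. Our argument does not identify the characters for which $\mu=0$, and says nothing about the trivial character. We explain the obstruction in \S\ref{sec:remarks}.
\end{remark}

\subsection{Interpreting our results in terms of Teichm\"uller sums}
Let $\Teich\subset\Zp^\times$ be the group of roots of unity. A branch of a $p$-adic $L$-function has positive $\mu$-invariant precisely when a weighted sum of the $\Teich$-translates of a measure vanishes modulo $p$. For Dirichlet $L$-functions, such relations were excluded by Ferrero and Washington \cite{FW}. Sinnott \cite{Si} gave another proof, which uses that the Fourier transform of the measure is a rational function. No such description is known for cusp forms.

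We use instead that a modular symbol gives a measure for \emph{every} pair of cusps $(c,b)$, and that this measure has the form $F_c-F_b$. Each pair comes with its own action of $\Teich$, by rotation about $c$ and $b$. On a complete bipartite graph of cusps, the number of unknowns $F_c$ is the number of vertices, whereas the number of Teichm\"uller relations is the number of edges. For a suitable graph with $4p-5$ vertices, we show that the relations force each $F_c-F_b$ to be periodic modulo $p^6$ (Theorem~\ref{thm:rigid}). In characteristic $p$, a M\"obius transformation close to the identity acts on the leading Mahler coefficients of a function as a translation. The system therefore becomes commutative to leading order, and it can be solved using Vandermonde determinants and a resultant.

We apply this to a space of modular symbols of dimension about $M$. If few twists had $\mu=0$, some non-zero element of the space would satisfy the relations on every edge. Its measures would then vanish, and we show that this contradicts a form of Ihara's lemma. The primes in $\cL$ are the determinants of the edges.

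\subsection{Organisation}
In \S\ref{sec:symbols}, we set up modular symbols and twisted Mazur--Tate elements. The rigidity theorem is proved in \S\ref{sec:rigid}, which is independent of the other sections. In \S\ref{sec:nonzero}, we show that the measures we use are non-zero modulo $p$. Theorems~\ref{thmA} and~\ref{thmB} are proved in \S\ref{sec:proofs}. We close with examples and remarks in \S\ref{sec:remarks}.

\section{Modular symbols and twisted Mazur--Tate elements}\label{sec:symbols}
Throughout, $f=\sum a_nq^n\in S_2(\Gamma_0(N))$ is a normalised newform and $p\ge5$ is a prime not dividing $N$. We fix an embedding $\overline\QQ\hookrightarrow\overline\QQ_p$. Let $\cO$ be the valuation ring of $\overline\QQ_p$, with maximal ideal $\mm$ and residue field $\FF$. We fix $\chi$, $\varepsilon$ and $\nu$ as in Theorem~\ref{thmB}.

\subsection{Modular symbols}\label{ssec:symbols}
For $r,s\in\PP(\QQ)$, put
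\[
\phi(r,s)=\frac{\pi i}{\Omega^\varepsilon}\left(\int_s^rf(z)\,dz+\varepsilon\int_{-s}^{-r}f(z)\,dz\right).
\]
This symbol is $\Gamma_0(N)$-invariant and satisfies $\phi(-r,-s)=\varepsilon\phi(r,s)$. The map $\gamma\mapsto\phi(\gamma r,r)$ is a homomorphism on $\Gamma_0(N)$ that does not depend on $r$. We choose the period $\Omega^\varepsilon$ so that $\phi$ takes algebraic values and
\begin{equation}\label{eq:norm}
\text{the values $\phi(\gamma r,r)$, for $\gamma\in\Gamma_1(N)$, generate $\cO$ as an $\cO$-module.}
\end{equation}
At an Eisenstein prime, the remaining values of $\phi$ need not be integral. For every prime $q\nmid N$, we have the Hecke relation
\begin{equation}\label{eq:hecke}
\phi(qr,qs)+\sum_{u=0}^{q-1}\phi\Bigl(\frac{r+u}q,\frac{s+u}q\Bigr)=a_q\,\phi(r,s).
\end{equation}

\subsection{Mazur--Tate elements and $p$-adic $L$-functions}
We identify $G_n$ with $(\ZZ/p^{n+1}\ZZ)^\times/\Teich$ and write $\sigma_x$ for the class of $x$. Let $\psi$ be a character modulo $m$, where $(m,Np)=1$ and $\psi\chi(-1)=\varepsilon$. Define
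\[
\theta_n(\psi;m)=\sum_{x\in(\ZZ/mp^{n+1}\ZZ)^\times}\psi\chi(x)\,\phi\Bigl(\infty,\frac{x}{mp^{n+1}}\Bigr)\sigma_x\in\overline\QQ_p[G_n].
\]
When $m$ is the conductor of $\psi$, this is the Mazur--Tate element $\theta_n(f,\psi\chi)$. As usual, if $\theta=\sum_{j<p^n}c_j(\sigma_{1+p}-1)^j$, then $\mu(\theta)=\min_j\ord_p(c_j)$ and $\lambda(\theta)$ is the least index attaining the minimum. Let $\pi$ and $\cor$ denote the projection and corestriction between consecutive layers.

\begin{lemma}\label{lem:MT}
Suppose that $\psi$ is non-trivial.
\begin{itemize}[leftmargin=0.8cm]
\item[(1)] We have $\theta_n(\psi;m)\in\cO[G_n]$.
\item[(2)] If $q\nmid mNp$ is prime, then $\theta_n(\psi;qm)=\bigl(a_q-\psi\chi(q)\sigma_q-\psi\chi(q)^{-1}\sigma_q^{-1}\bigr)\theta_n(\psi;m)$.
\item[(3)] For $n\ge1$, we have $\pi(\theta_{n+1}(\psi;m))=a_p\theta_n(\psi;m)-\cor(\theta_{n-1}(\psi;m))$.
\end{itemize}
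\end{lemma}
\begin{proof}
The cusps $x/mp^{n+1}$ have the same denominator, which is prime to $N$, so they are $\Gamma_1(N)$-equivalent. By \eqref{eq:norm}, the numbers $\phi(\infty,x/mp^{n+1})$ are congruent to each other modulo $\cO$. Since $\psi\chi$ sums to zero on each fibre of $x\mapsto\sigma_x$, part (1) follows. Parts (2) and (3) are the standard consequences of \eqref{eq:hecke}; see \cite[\S1.3]{MT}.
\end{proof}

If $f$ is ordinary at $p$, let $\alpha$ be the unit root of $x^2-a_px+p$ and put $\kappa=\alpha^{-1}$. Otherwise, put $\kappa=0$. For $n\ge1$, set
\[
\theta_n^*(\psi;m)=\theta_n(\psi;m)-\kappa\,\cor(\theta_{n-1}(\psi;m)).
\]
This is given by the same sum as $\theta_n(\psi;m)$, with $\phi(\infty,r)$ replaced by
\[
\phi^*(r)=\phi(\infty,r)-\kappa\,\phi(\infty,pr).
\]
In the ordinary case, the elements $\alpha^{-n-1}\theta_n^*(\psi;m)$ are compatible under $\pi$. When $m$ is the conductor of $\psi$, their limit is $L_p(f,\psi\chi)$.

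\begin{defn}
For $\psi\ne1$, let $\Theta(\psi;m)$ be the sequence of reductions $\theta_n^*(\psi;m)\bmod\mm$, indexed by the integers $n\ge1$ with $n\equiv\nu\pmod 2$.
\end{defn}

\begin{lemma}\label{lem:good}
Suppose that $m$ is square-free and $\Theta(\psi;m)\ne0$. Then the primitive character inducing $\psi$ satisfies (a) and (b) of Theorem~\ref{thmB}.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:MT}(1) and (2), we may assume that $m$ is the conductor of $\psi$. In the ordinary case, the hypothesis says that $\mu(L_p(f,\psi\chi))=0$. Hence $\theta_n^*$ has the same Iwasawa invariants as $L_p(f,\psi\chi)$ for $n\gg0$. The difference $\theta_n-\theta_n^*=\kappa\,\cor(\theta_{n-1})$ is integral, and its reduction is divisible by $(\sigma_{1+p}-1)^{p^n-p^{n-1}}$. This gives (a).

In the non-ordinary case, $\pi(\theta_{n+2})\equiv-\cor(\theta_n)\pmod\mm$. Thus $\mu(\theta_n)=0$ implies $\mu(\theta_{n+2})=0$, which gives (b).
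\end{proof}

\subsection{Symbols attached to lattices}\label{ssec:lattices}
Let $\ZZ_{(N)}$ be the ring of rational numbers with denominator prime to $N$. Let $\Sigma$ be the group of elements of $\GL_2(\ZZ_{(N)})$ that have positive determinant and are upper triangular modulo $N$. By a \emph{lattice} we mean a lattice $\Lambda\subset\QQ^2$ with $\Lambda\otimes\ZZ_{(N)}=\ZZ_{(N)}^2$.

Since $\SL_2(\ZZ)$ surjects onto $\SL_2(\ZZ/N\ZZ)$, there is $g\in\Sigma$ with $g\Lambda=\ZZ^2$, and we may even take $g\equiv\mat100{\det g}\pmod N$. The coset $\Gamma_0(N)g$ depends only on $\Lambda$. We put $\phi_\Lambda(r,s)=\phi(gr,gs)$. By construction and by \eqref{eq:hecke},
\begin{equation}\label{eq:lattice}
\phi_{\gamma\Lambda}(\gamma r,\gamma s)=\phi_\Lambda(r,s)\quad(\gamma\in\Sigma),\qquad\sum_{[\Lambda:\Lambda']=p}\phi_{\Lambda'}=a_p\phi_\Lambda.
\end{equation}
For $Q$ prime to $N$ and $\xi\in\PP(\ZZ/Q\ZZ)$, let $\Lambda_\xi\subset\ZZ^2$ be the inverse image of the line $\xi$. If $\xi=(s:1)$ with $s\in\ZZ$, we may take $g=Q^{-1}\mat1{-s}0Q$, so that
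\begin{equation}\label{eq:explicit}
\phi_{\Lambda_\xi}(\infty,r)=\phi\bigl(\infty,(r-s)/Q\bigr).
\end{equation}

Let $M>1$ be square-free and prime to $Np$. Given $z\in\PP(\ZZ/M\ZZ)$ and a vertex $v$ of the Bruhat--Tits tree of $\SL_2(\Qp)$, let $\Lambda_{z,v}$ be a lattice that agrees with $\Lambda_z$ away from $p$ and lies in the class $v$ at $p$. It is unique up to a power of $p$, so $\phi_{z,v}=\phi_{\Lambda_{z,v}}$ is well defined.

Fix a non-empty subset $Z\subset\PP(\ZZ/M\ZZ)$. Let $\cP$ be the set of cusps that differ from every $z\in Z$ modulo every prime $q\mid M$. This set is stable under
\[
\Gamma=\ker\bigl(\SL_2(\ZZ[1/p])\to\SL_2(\ZZ/NM\ZZ)\bigr).
\]

\begin{lemma}\label{lem:integral}
For $r,s\in\cP$ and $z,z'\in Z$, we have $\phi_{z,v}(r,s)-\phi_{z',v}(r,s)\in\cO$.
\end{lemma}
\begin{proof}
Choose $\Lambda=\Lambda_{z,v}$ and $\Lambda'=\Lambda_{z',v}$ with the same completion at $p$. They have the same covolume, so we may choose the corresponding $g,g'\in\Sigma$ to be congruent modulo $N$. Let $u\in\ZZ^2$ be a primitive vector on the line $r$. Since $r\in\cP$, the groups $\Lambda\cap\QQ u$ and $\Lambda'\cap\QQ u$ are both generated by $Mp^ju$, for the same $j$. Thus $g(Mp^ju)$ and $g'(Mp^ju)$ are primitive vectors that are congruent modulo $N$, and the cusps $gr$ and $g'r$ are $\Gamma(N)$-equivalent. The same holds for $s$. The difference in question is $\phi(gr,g'r)-\phi(gs,g's)$, which lies in $\cO$ by \eqref{eq:norm}.
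\end{proof}

For a finite set $S$, let $\FF[S]^0\subset\FF[S]$ be the subspace of elements of degree zero. For $w=\sum w_z[z]\in\FF[Z]^0$ and $r,s\in\cP$, define
\[
\Phi_w(r,s)(v)=\sum_{z\in Z}w_z\cdot\bigl(\phi_{z,v}(r,s)-\phi_{z_0,v}(r,s)\bmod\mm\bigr)\in\FF.
\]
This does not depend on the choice of $z_0\in Z$.

A \emph{ball} $B\subset\PP(\Qp)$ is the set of ends through an oriented edge $v^-(B)\to v(B)$ of the tree. Its \emph{children} are the $p$ balls given by the other edges leaving $v(B)$. If $B=x+p^n\Zp$ with $x\in\Zp$ and $n\ge1$, then $v(B)$ and $v^-(B)$ are the classes of the lattices attached to $(x:1)$ modulo $p^n$ and modulo $p^{n-1}$, respectively. We put
\[
\Phi_w^*(r,s)(B)=\Phi_w(r,s)(v(B))-\kappa\,\Phi_w(r,s)(v^-(B)).
\]
Then $\Phi_w^*(r,s)+\Phi_w^*(s,t)=\Phi_w^*(r,t)$, and \eqref{eq:lattice} gives
\begin{equation}\label{eq:equiv}
\Phi_w^*(\gamma r,\gamma s)(\gamma B)=\Phi_w^*(r,s)(B)\qquad(\gamma\in\Gamma).
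\end{equation}
We call $B$ \emph{admissible} if the distance from $v(B)$ to the standard vertex is congruent to $\nu+1$ modulo $2$. This property is preserved by $\SL_2(\Qp)$. The admissible balls in $\Zp^\times$ are the sets $x+p^{n+1}\Zp$ with $n\equiv\nu\pmod2$.

The next lemma reflects the absence of a Haar measure in characteristic $p$.

\begin{lemma}\label{lem:haar}
Let $F=\Phi_w^*(r,s)$ and let $B_0$ be a ball. Suppose that, for all but finitely many non-admissible balls $B'\subset B_0$, the function $F$ is constant on the set of children of $B'$. Then $F$ vanishes on every admissible ball contained in $B_0$.
\end{lemma}
\begin{proof}
Write $SF(B')$ for the sum of $F$ over the children of $B'$. By \eqref{eq:lattice}, the sum of $\Phi_w(r,s)$ over the neighbours of $v$ is $a_p\Phi_w(r,s)(v)$. In the ordinary case, this gives $SF=\alpha F$, and hence
\[
F(B)=\alpha^{-2}\sum_{B'\text{ child of }B}SF(B').
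\]
In the non-ordinary case, it gives $F(B)=-SF(B')$ for any child $B'$ of $B$. A sum of $p$ equal elements of $\FF$ is zero, so $F$ vanishes on all sufficiently small admissible balls in $B_0$. The same formulas then show that it vanishes on all of them.
\end{proof}

\section{General results on Teichm\"uller sums}\label{sec:rigid}
Let $\cC$ be the space of locally constant functions $\Zp\to\FF$, and let $(TF)(t)=F(t+1)-F(t)$. Every element of $\cC$ is killed by a power of $T$, so $\cC$ is an $\FF[[T]]$-module. For $c\in\Zp$, the element $[c]=(1+T)^c$ acts as translation by $c$. If $c\ne c'$, then
\begin{equation}\label{eq:val}
[c]-[c']\in T^{p^{\ord_p(c-c')}}\cdot\FF[[T]]^\times.
\end{equation}
Put $\cC_d=\ker T^{d+1}$ for $d\ge0$, and $\cC_d=0$ for $d<0$. The space $\cC_d$ consists of the $\FF$-linear combinations of reductions of polynomials in $\Qp[t]$ of degree at most $d$ that map $\Zp$ to $\Zp$. In particular, $\cC_d\,\cC_{d'}\subset\cC_{d+d'}$, and $\cC_d$ is stable under the substitutions $t\mapsto ut+c$ with $u\in\Zp^\times$ and $c\in\Zp$.

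\begin{lemma}\label{lem:perturb}
Let $H(t)=\sum_{j\ge0}h_jt^j\in\Zp[[t]]$ satisfy $\ord_p(h_j)\ge3\max(1,j-1)$ for all $j$. If $F\in\cC_d$, then
\[
F(t+H(t))-F(t)\in\cC_{d-p^3+2}.
\]
\end{lemma}
\begin{proof}
Write $h_j=p^{m_j}c_j$, where $m_j=3\max(1,j-1)$. For each $t\in\Zp$, we have $[H(t)]=\prod_j(1+T^{p^{m_j}})^{c_jt^j}$. Expanding the product gives the finite sum
\[
F(t+H(t))=\sum_{n_0,n_1,\ldots\ge0}\ \prod_j\binom{c_jt^j}{n_j}\cdot\bigl(T^{\sum_jn_jp^{m_j}}F\bigr)(t).
\]
The term indexed by $(n_j)$ lies in $\cC_{d-\sum_jn_j(p^{m_j}-j)}$. The term with all $n_j=0$ is $F(t)$, and $p^{m_j}-j\ge p^3-2$ for every $j$.
\end{proof}

We now describe the bipartite graph. Put
\[
I=\{0,1,\dots,2p-4\},\qquad\cB=\{\beta+p^3j:\ \beta\in\{0,p\},\ 0\le j\le p-2\}.
\]
For each $i\in I$, let $u_i\in\Zp$ satisfy $u_i\equiv p^3i\pmod{p^6}$. For $b\in\cB$, define
\[
\rho_{i,b}(y)=\frac{y+b}{1+u_iy}.
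\]
This element of $\mathrm{PGL}_2(\Zp)$ preserves $\Zp^\times$, and it sends $\infty$ to $1/u_i$ and $0$ to $b$.

\begin{theorem}\label{thm:rigid}
Let $\chi:\Teich\to\FF^\times$ be a character. Let $F_i$ $(i\in I)$ and $F'_b$ $(b\in\cB)$ be locally constant functions $\Zp^\times\to\FF$ such that
\begin{equation}\label{eq:teich}
\sum_{\eta\in\Teich}\chi(\eta)\,(F_i-F'_b)\bigl(\rho_{i,b}(\eta y)\bigr)=0
\end{equation}
for all $i\in I$, $b\in\cB$ and $y\in\Zp^\times$. Then every difference $F_i-F'_b$ is invariant under $x\mapsto x+p^6$.
\end{theorem}
\begin{proof}
Write $e=p-1$, so that $I=\{0,\dots,2e-2\}$. Subtracting $F_0$ from all the functions, we may assume that $F_0=0$. Let $d\ge0$ be minimal such that $F(x+p^3t)\in\cC_d$ for every $x\in\Zp^\times$ and every $F$ among the $F_i$ and the $F'_b$. If $d<p^3$, these functions of $t$ are killed by $T^{p^3}=[p^3]-1$, which is the assertion. We therefore suppose that $d\ge p^3$, and put $d'=d-p^3+2>0$. Note that $T^LF\in\cC_{d'}$ if and only if $F\in\cC_{d'+L}$.

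\smallskip\noindent\emph{Step 1: linearisation.}
Fix $y_0\in\Zp^\times$ and $\beta\in\{0,p\}$. Put
\[
x_\eta=\eta y_0+\beta,\qquad F^\eta(t)=F(x_\eta+p^3\eta t).
\]
Then $F^\eta\in\cC_d$ for each of our functions $F$. For $b=\beta+p^3j$, expanding the denominator of $\rho_{i,b}$ gives
\[
\rho_{i,b}\bigl(\eta(y_0+p^3t)\bigr)=x_\eta+p^3\eta\bigl(t+j\eta^{-1}-iy_0x_\eta+H(t)\bigr)
\]
for some $H\in p^3\Zp[[t]]$. The left-hand side lies in $\Zp[[p^3t]]$, so $H$ satisfies the hypothesis of Lemma~\ref{lem:perturb}. Set $U_\eta=[-y_0x_\eta]$ and $V_\eta=[\eta^{-1}]$. By the lemma, \eqref{eq:teich} implies that
\begin{equation}\label{eq:linear}
\sum_\eta\chi(\eta)\,U_\eta^i\,V_\eta^j\,\bigl(F_i^\eta-(F'_{\beta+p^3j})^\eta\bigr)\in\cC_{d'}\qquad(0\le i\le2e-2,\ 0\le j\le e-1).
\end{equation}
The numbers $y_0x_\eta$ are distinct modulo $p$, and so are the numbers $\eta^{-1}$. By \eqref{eq:val}, the Vandermonde determinants of $(U_\eta)_\eta$ and of $(V_\eta)_\eta$ both have $T$-adic valuation
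\[
L_1=e(e-1)/2.
\]

\smallskip\noindent\emph{Step 2: eliminating the $F'_b$.}
Write $\prod_\eta(S-U_\eta)=\sum_{m=0}^eA_mS^m$. For $0\le i\le e-2$, multiply the relation \eqref{eq:linear} of index $(i+m,j)$ by $A_m$ and sum over $m$. The terms involving $F'_b$ cancel, and we are left with
\[
\sum_\eta V_\eta^j\cdot\chi(\eta)U_\eta^i\sum_{m=0}^eA_mU_\eta^mF_{i+m}^\eta\in\cC_{d'}\qquad(0\le j\le e-1).
\]
Apply the adjugate of the Vandermonde matrix $(V_\eta^j)$ and take the component $\eta=1$. This gives
\begin{equation}\label{eq:recurrence}
\sum_{m=0}^eA_mU_1^mF^1_{i+m}\in\cC_{d'+L_1}\qquad(0\le i\le e-2).
\end{equation}
Put $x=y_0+\beta$, so that $F_i^1(t)=F_i(x+p^3t)$. We have $\sum_mA_mU_1^mS^m=U_1^e\,(S-1)R_\beta(S)$, where
\[
R_\beta(S)=\prod_{\eta\ne1}\bigl(S-[(x-\beta)^2(1-\eta)]\bigr)=\sum_{m=0}^{e-1}R_{\beta,m}S^m.
\]
In terms of the functions $g_i(t)=(F_{i+1}-F_i)(x+p^3t)$, for $0\le i\le2e-3$, the relation \eqref{eq:recurrence} reads
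\begin{equation}\label{eq:sylvester}
\sum_{m=0}^{e-1}R_{\beta,m}\,g_{i+m}\in\cC_{d'+L_1}\qquad(0\le i\le e-2).
\end{equation}
Since $y_0$ was arbitrary, \eqref{eq:sylvester} holds for every $x\in\Zp^\times$ and for both values of $\beta$.

\smallskip\noindent\emph{Step 3: comparing the two values of $\beta$.}
For fixed $x$, the relations \eqref{eq:sylvester} form a system of $2e-2$ equations in the $2e-2$ functions $g_i$. Its matrix is the Sylvester matrix of $R_0$ and $R_p$, whose determinant is
\[
\pm\prod_{\eta,\eta'\ne1}\bigl([x^2(1-\eta)]-[(x-p)^2(1-\eta')]\bigr).
\]
If $\eta\ne\eta'$, the two exponents differ by a unit. If $\eta=\eta'$, they differ by $p(2x-p)(1-\eta)$, which has valuation one. By \eqref{eq:val}, the determinant has $T$-adic valuation
\[
L_2=(e-1)(e-2)+(e-1)p.
\]
Applying the adjugate and recalling that $F_0=0$, we obtain
\begin{equation}\label{eq:left}
F_i(x+p^3t)\in\cC_{d'+L_1+L_2}\qquad(i\in I,\ x\in\Zp^\times).
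\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{eq:linear} and \eqref{eq:left}, for each $b=\beta+p^3j$ we have
\[
\sum_\eta U_\eta^i\cdot\chi(\eta)V_\eta^j(F'_b)^\eta\in\cC_{d'+L_1+L_2}\qquad(0\le i\le e-1).
\]
The adjugate of $(U_\eta^i)$ now gives $F'_b(x+p^3t)\in\cC_{d'+2L_1+L_2}$ for all $x\in\Zp^\times$. As $p\ge5$,
\[
2L_1+L_2=(e-1)(3e-1)<3p^2<p^3-2.
\]
Hence $d'+2L_1+L_2<d$, which contradicts the minimality of $d$.
\end{proof}

\section{Non-vanishing of modular symbols modulo $p$}\label{sec:nonzero}
We keep the notation of \S\ref{ssec:lattices}. In this section we assume that every prime $q\mid M$ satisfies $q\ge5$ and $q\not\equiv1\pmod p$.

\begin{proposition}\label{prop:nonzero}
Let $c,b\in\cP$ be cusps that do not lie in $\Zp^\times$ and are distinct modulo every prime dividing $M$. Let $w\in\FF[Z]^0$. If $\Phi_w^*(c,b)$ vanishes on all admissible balls contained in $\Zp^\times$, then $w=0$.
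\end{proposition}

No Teichm\"uller sum appears here, and the statement is of the same nature as the unconditional results of \cite{HY}. We give a direct proof of the form we need, starting with three lemmas.

\subsection{Ihara's lemma}
Let $\cH=\varinjlim_L\Hom(\Gamma(L),\FF)$. A homomorphism on a congruence subgroup of $\SL_2(\QQ)$ defines a class in $\cH$, which is zero if and only if the kernel contains some $\Gamma(L)$. The group $\GL_2(\QQ)$ acts on $\cH$ by conjugation. For a lattice $\Lambda$, the map $\gamma\mapsto\phi_\Lambda(\gamma r,r)\bmod\mm$ is a homomorphism on
\[
\{\gamma\in\SL_2(\QQ):\ \gamma\Lambda=\Lambda,\ \gamma\equiv1\bmod N\}.
\]
We denote its class by $h_\Lambda$, and abbreviate $h_{\Lambda_{z,v}}$ to $h_{z,v}$. Then $\gamma h_\Lambda=h_{\gamma\Lambda}$ for $\gamma\in\Sigma$.

\begin{lemma}\label{lem:noncong}
The class $h_\Lambda$ is non-zero.
\end{lemma}
\begin{proof}
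We may assume that $\Lambda=\ZZ^2$. The homomorphism is then defined on $\Gamma_1(N)$, where it is non-zero by \eqref{eq:norm}. It kills $\mat1101$ and $\mat10N1$, since each of these fixes a cusp. These two matrices generate $\Gamma_1(N)/\Gamma(L)$ for every multiple $L$ of $N$. So the homomorphism cannot vanish on $\Gamma(L)$.
\end{proof}

For a prime $q$ and an integer $L$ prime to $q$, let $\Gamma^{(q)}(L)$ be the principal congruence subgroup of level $L$ in $\SL_2(\ZZ[1/q])$. Let $v$ be a vertex of the tree of $\SL_2(\QQ_q)$. We say that $h\in\cH$ is \emph{unramified at $v$} if it is represented by a homomorphism on the stabiliser of $v$ in some $\Gamma^{(q)}(L)$. The following argument goes back to Ihara and Serre.

\begin{lemma}\label{lem:ihara}
Let $q\ge5$ be a prime with $q\not\equiv1\pmod p$, possibly equal to $p$. Let $h\in\cH$.
\begin{itemize}[leftmargin=0.8cm]
\item[(1)] If $h$ is unramified at two adjacent vertices, then $h=0$.
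\item[(2)] If $q\ne p$ and $h$ is fixed by $\Gamma(L)$ for some $L$ prime to $q$, then $h$ is unramified at the standard vertex.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $h_0,h_1$ represent $h$ on the two stabilisers $\Delta_0,\Delta_1\subset\Gamma^{(q)}(L)$. The difference $h_0-h_1$ vanishes on a congruence subgroup. After enlarging $L$, it is therefore $q$-adically continuous on $\Delta_0\cap\Delta_1$, and so extends to the closure of this group. By strong approximation, the closure is an Iwahori subgroup of $\SL_2(\QQ_q)$. Since $q\ge5$, its abelianisation is $\FF_q^\times$, which has order prime to $p$. Hence $h_0=h_1$ on $\Delta_0\cap\Delta_1$.

The group $\Gamma^{(q)}(L)$ is the amalgam of $\Delta_0$ and $\Delta_1$ along their intersection \cite[II.1.4]{Trees}, so $h_0$ and $h_1$ extend to a homomorphism on $\Gamma^{(q)}(L)$. Its image is finite, as the group is finitely generated. Every subgroup of finite index in $\SL_2(\ZZ[1/q])$ is a congruence subgroup \cite{Se}, so $h=0$.

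(2) Represent $h$ by a homomorphism on $\Gamma(L'q^a)$, where $L\mid L'$ and $q\nmid L'$. It has finitely many conjugates under $\Gamma(L)$, and they have the same class in $\cH$. After enlarging $L'$ and $a$, it is thus invariant. The obstruction to extending it to $\Gamma(L')$ lies in
\[
H^2(\SL_2(\ZZ/q^a\ZZ),\FF)=H^2(\SL_2(\FF_q),\FF).
\]
A Sylow $p$-subgroup $P$ of $\SL_2(\FF_q)$ is cyclic and is inverted by an element of its normaliser. Inversion acts on $H^2(P,\FF)$ as $-1$, so the obstruction group is zero.
\end{proof}

Write $W_q=\FF[\PP(\FF_q)]^0$, and identify $\FF[\PP(\ZZ/M\ZZ)]$ with $\bigotimes_{q\mid M}\FF[\PP(\FF_q)]$.

\begin{lemma}\label{lem:module}
Let $w\in\FF[\PP(\ZZ/M\ZZ)]$ be non-zero. Suppose that, for each $q\mid M$, the reduction of its support modulo $q$ omits at least two points. Then the $\SL_2(\ZZ/M\ZZ)$-module generated by $w$ contains $\bigotimes_{q\mid M}W_q$.
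\end{lemma}
\begin{proof}
By double transitivity, we may assume that $w$ is supported on $(\ZZ/M\ZZ)^\times$. Let $\zeta\in\FF$ be a primitive $M$-th root of unity, and expand $w$ in the vectors $e_j=\sum_{x\in\ZZ/M\ZZ}\zeta^{jx}[x]$. The map sending $w$ to its coefficients at the units $j$ is injective. Indeed, for prime $M$, an element of the kernel is a multiple of $e_0$ with zero coefficient at $[0]$, and the general case follows by taking tensor products.

The $e_j$ are eigenvectors for the translations, with distinct characters. Hence the module generated by $w$ contains some $e_j$ with $j$ a unit. This vector is a pure tensor. It therefore suffices to show, for $M=q$ and $j\ne0$, that the module $S$ generated by $e_j$ is $W_q$.

If $p\nmid q+1$, then $\SL_2(\FF_q)$ has order prime to $p$, and $W_q$ is irreducible by double transitivity. Suppose that $p\mid q+1$. Under translations, $W_q$ is the sum of $q$ distinct eigenlines, spanned by the $e_j$ with $j\ne0$ and by the constant vector $\mathbf1$. Averaging a vector of $S$ with non-zero coefficient at $[\infty]$ shows that $\mathbf1\in S$. The diagonal matrices permute the remaining eigenlines in two orbits, which are exchanged by $\GL_2(\FF_q)$. So if $S\ne W_q$, then $W_q/\FF\mathbf1$ is the direct sum of two $\SL_2(\FF_q)$-modules of dimension $(q-1)/2$.

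A Sylow $p$-subgroup $P$ is cyclic and acts freely on $\PP(\FF_q)$, and the number of its orbits is prime to $p$. Consequently $\FF[\PP(\FF_q)]\cong\FF[P]\oplus F$, where $\mathbf1$ lies in the first summand and $F\subset W_q$ is free. Thus $W_q/\FF\mathbf1$ is the sum of a free $\FF[P]$-module and one indecomposable module. By the Krull--Schmidt theorem, one of the two summands of dimension $(q-1)/2$ is free. This is impossible, because $p\nmid q-1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nonzero}}
Let $r\in\cP\cap\Zp^\times$. We first show that
\begin{equation}\label{eq:support}
\Phi_w^*(r,c)(B)=0\quad\text{for every admissible ball $B$ containing neither $r$ nor $c$.}
\end{equation}
Choose a coordinate $t$ on $\PP$, defined over $\QQ$, with $t(r)=\infty$. For $s\in\{c,b\}$, let $\epsilon_s\in M_2(\QQ)$ be the projection onto the line $r$ along the line $s$, and put $\gamma_s=p^{-j}\epsilon_s+p^j(1-\epsilon_s)$. For a sufficiently divisible $j\ge1$, both $\gamma_c$ and $\gamma_b$ lie in $\Gamma$. They act by
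\[
\gamma_s(t)=t(s)+p^{-2j}(t-t(s)).
\]
So $\gamma_b^{-1}\gamma_c$ is translation by $\tau=(1-p^{2j})(t(b)-t(c))\ne0$.

Let $F_s=\Phi_w^*(r,s)$, which is $\gamma_s$-invariant by \eqref{eq:equiv}. For large $R$, the punctured neighbourhood $\cU=\{R<|t|_p<\infty\}$ of $r$ is contained in $\Zp^\times$ and is mapped into itself by $\gamma_c$ and by translation by $\pm\tau$. By hypothesis, $F_c$ and $F_b$ agree on the admissible balls in $\cU$. For such a ball $B$,
\[
F_c(B)=F_c(\gamma_cB)=F_b(\gamma_cB)=F_b(\gamma_b^{-1}\gamma_cB)=F_c(B+\tau).
\]
The children of a ball of radius at most $|\tau|_p$ are translates of each other by integer multiples of $\tau$. By Lemma~\ref{lem:haar}, $F_c$ vanishes on all admissible balls in $\cU$. Any ball avoiding $r$ and $c$ is carried into $\cU$ by a power of $\gamma_c$, and \eqref{eq:support} follows.

Now fix an admissible ball $B=1+p^{n+1}\Zp$, and write $v=v(B)$ and $v^-=v^-(B)$. Choose a cusp $r$ that reduces to $c$ modulo $M$ and to $2$ modulo $p$. For $\gamma\in\Gamma(NMp^{n+1})$, we may apply \eqref{eq:support} to both $r$ and $\gamma r$, which gives $\Phi_w^*(\gamma r,r)(B)=0$. In other words,
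\[
\sum_zw_zh_{z,v}=\kappa\sum_zw_zh_{z,v^-}\quad\text{in }\cH.
\]
The left-hand side is unramified at $v$ and the right-hand side is unramified at $v^-$. By Lemma~\ref{lem:ihara}(1) with $q=p$, both are zero.

Thus $w$ lies in the kernel of the linear map
\[
J:\FF[\PP(\ZZ/M\ZZ)]\to\cH,\qquad[z]\mapsto h_{z,v}.
\]
This map is equivariant for $\Gamma(Np^{n+1})$, which surjects onto $\SL_2(\ZZ/M\ZZ)$. Suppose that $w\ne0$. Its support omits $c$ and $b$ modulo every $q\mid M$, so $\ker J\supset\bigotimes_qW_q$ by Lemma~\ref{lem:module}.

Let $q\mid M$, and let $y\in\FF[\PP(\ZZ/(M/q)\ZZ)]$ satisfy $y\otimes W_q\subset\ker J$. Then $h=J(y\otimes[z])$ does not depend on $z\in\PP(\FF_q)$, so it is fixed by $\Gamma(Np^{n+1}M/q)$. By Lemma~\ref{lem:ihara}(2), it is unramified at the standard vertex of the tree at $q$. By its definition, it is also unramified at the neighbouring vertex $\Lambda_z\otimes\ZZ_q$. Hence $h=0$, that is, $y\otimes\FF[\PP(\FF_q)]\subset\ker J$. Applying this to the primes dividing $M$ in turn gives $J=0$. This contradicts Lemma~\ref{lem:noncong}. \qed

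\section{Proofs of main results}\label{sec:proofs}
\subsection{The choice of cusps}
We need to realise the graph of \S\ref{sec:rigid} by cusps whose determinants have no prime factor congruent to $1$ modulo $p$. We use the following case of the theorem of Green, Tao and Ziegler \cite{GT,GTM,GTZ}.

\emph{Let $\Psi_1,\dots,\Psi_k:\ZZ^2\to\ZZ$ be affine-linear forms with pairwise linearly independent linear parts, such that no prime divides every value of $\Psi_1\cdots\Psi_k$. Then any non-empty open convex cone on which the linear parts are positive contains $\gg Y^2/(\log Y)^k$ lattice points of norm at most $Y$ at which all the $\Psi_j$ are prime, as $Y\to\infty$.}

\begin{lemma}\label{lem:cusps}
For each $i\in I$, there are coprime non-zero integers $x_i,y_i$ such that $N\mid y_i$, $p\nmid x_i$ and $y_i/x_i\equiv p^3i\pmod{p^6}$, and such that for every $b\in\cB$
\[
\ell_{i,b}=x_i-by_i
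\]
is a prime that is congruent to $2$ modulo $p$ and does not divide $N$.
\end{lemma}
\begin{proof}
Choose $y'\in N\ZZ$ with $y'\equiv2p^3i\pmod{p^6}$. Put $x=2+p^6s$ and $y=y'+p^6Nt$, and consider the forms $x-by$ in the variables $(s,t)$. Their linear parts are pairwise independent, and are positive on a cone around $(1,0)$. All the forms are congruent to $2$ modulo $p$. For a prime $q\ne p$, we can arrange that $x\equiv1$ and $y\equiv0\pmod q$. So the theorem above applies. Only $O(Y)$ of the resulting points have $y=0$ or have some form dividing $N$, and we take any other one. Then $x$ and $x-py$ are distinct primes, so $x$ and $y$ are coprime.
\end{proof}

We fix such integers, which depend only on $N$ and $p$. Put
\[
c_i=x_i/y_i,\qquad u_i=y_i/x_i,\qquad\cL=\{\ell_{i,b}:\ i\in I,\ b\in\cB\},\qquad D=\prod_{\ell\in\cL}\ell.
\]
There are $4p-5$ cusps among the $c_i$ and the $b\in\cB$, and none of them lies in $\Zp^\times$. The number of pairs $(i,b)$ is $(2p-3)(2p-2)<4p^2$.

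\subsection{Proof of Theorem~\ref{thmB}}
Let $M>1$ be square-free and satisfy \eqref{eq:M}. For $\ell\in\cL$, let $\cV_\ell$ be the $\FF$-span of the sequences $\Theta(\psi;\ell M)$, where $\psi$ runs over the non-trivial characters modulo $\ell M$ with $\psi\chi(-1)=\varepsilon$.

\begin{theorem}\label{thm:span}
We have
\[
\sum_{i\in I}\sum_{b\in\cB}\dim_\FF\cV_{\ell_{i,b}}\ \ge\ \prod_{q\mid M}(q-4p).
\]
\end{theorem}
\begin{proof}
Let $Z$ be the set of points of $\PP(\ZZ/M\ZZ)$ that differ from all of our $4p-5$ cusps modulo every $q\mid M$. These cusps then lie in $\cP$, and
\[
\dim\FF[Z]^0\ge\prod_{q\mid M}(q-4p+6)-1\ge\prod_{q\mid M}(q-4p).
\]
We shall construct an injection $\FF[Z]^0\to\bigoplus_{i,b}\cV_{\ell_{i,b}}$.

Fix $(i,b)$, and write $c=c_i$, $\ell=\ell_{i,b}$ and $\rho=\rho_{i,b}$. Choose $\gamma\in\Gamma_0(N)$ with bottom row $(-y_i,x_i)$. Then $\gamma c=\infty$ and $\gamma b=t/\ell$ for some integer $t$ prime to $\ell$. The matrix $\delta=\mat{-\ell}t01\gamma$ has determinant $-\ell$, and it sends $c$ to $\infty$ and $b$ to $0$. It follows that $\delta z\in(\ZZ/M\ZZ)^\times$ for $z\in Z$. Let $x(z)\in(\ZZ/\ell M\ZZ)^\times$ be congruent to $t$ modulo $\ell$ and to $\delta z$ modulo $M$. Moreover, $\delta\rho\in\mathrm{PGL}_2(\Zp)$ fixes $0$ and $\infty$, so it is multiplication by some $u\in\Zp^\times$.

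Let $n\ge1$ with $n\equiv\nu\pmod2$, and put $Q=Mp^{n+1}$. Let $y\in\Zp^\times$ and $B=\rho(y)+p^{n+1}\Zp$. For $z\in Z$, let $\xi\in\PP(\ZZ/Q\ZZ)$ have components $z$ and $\rho(y)$. It differs from $c$ modulo every prime dividing $Q$, so $\gamma\xi=(s:1)$ for some $s\in\ZZ$. We apply \eqref{eq:lattice} and \eqref{eq:explicit}, first modulo $Q$ and then modulo $Q/p$, to obtain
\begin{equation}\label{eq:edge}
\phi_{z,v(B)}(c,b)-\kappa\,\phi_{z,v^-(B)}(c,b)=\phi^*\Bigl(\frac{t-\ell s}{\ell Q}\Bigr).
\end{equation}
The numerator is congruent to $\delta\xi$ modulo $Q$. Hence it is congruent to $x(z)$ modulo $\ell M$ and to $uy$ modulo $p^{n+1}$.

Given $w\in\FF[Z]^0$, choose a lift $\sum\tilde w_z[z]\in\cO[Z]$ of degree zero. For a character $\psi$ modulo $\ell M$, put
\[
\hat w(\psi)=\frac1{|(\ZZ/\ell M\ZZ)^\times|}\sum_{z\in Z}\tilde w_z\,\psi(x(z))^{-1}.
\]
No prime factor of $\ell M$ is $0$ or $1$ modulo $p$, so $\hat w(\psi)\in\cO$, and its reduction depends linearly on $w$. Furthermore, $\hat w(1)=0$. Define
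\[
R_{i,b}(w)=\sum_{\psi\ne1,\ \psi\chi(-1)=\varepsilon}\hat w(\psi)\,\Theta(\psi;\ell M)\in\cV_\ell.
\]
In \eqref{eq:edge}, replace $y$ by $\eta y$, multiply by $\chi(\eta)\tilde w_z$, and sum over $\eta$ and $z$. We detect the class of the numerator modulo $\ell M$ by orthogonality of characters. The trivial character contributes zero because $\hat w(1)=0$. The characters with $\psi\chi(-1)=-\varepsilon$ contribute zero because $\phi^*(-r)=\varepsilon\phi^*(r)$. Reducing modulo $\mm$, we find that
\begin{equation}\label{eq:coefficient}
\chi(uy)\sum_{\eta\in\Teich}\chi(\eta)\,\Phi_w^*(c_i,b)\bigl(\rho_{i,b}(\eta y)+p^{n+1}\Zp\bigr)
\end{equation}
is the coefficient of $\sigma_{uy}$ in the $n$-th component of $R_{i,b}(w)$.

Suppose now that $R_{i,b}(w)=0$ for all $(i,b)$. For each $n\ge1$ with $n\equiv\nu\pmod 2$, define functions on $\Zp^\times$ by
\[
F_i(x)=\Phi_w^*(c_i,c_0)(x+p^{n+1}\Zp),\qquad F'_b(x)=\Phi_w^*(b,c_0)(x+p^{n+1}\Zp).
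\]
The vanishing of \eqref{eq:coefficient} is precisely the hypothesis \eqref{eq:teich}. By Theorem~\ref{thm:rigid},
\[
(F_0-F'_0)(x)=\Phi_w^*(c_0,0)(x+p^{n+1}\Zp)
\]
depends only on $x$ modulo $p^6$. In particular, for $n\ge6$, the function $\Phi_w^*(c_0,0)$ is constant on the children of each ball $x+p^n\Zp\subset\Zp^\times$. By Lemma~\ref{lem:haar}, it vanishes on all admissible balls in $\Zp^\times$.

The cusps $c_0$ and $0$ are distinct modulo every $q\mid M$, since their determinant is $\ell_{0,0}\nmid M$. Proposition~\ref{prop:nonzero} therefore gives $w=0$. Thus $(R_{i,b})_{i,b}$ is injective.
\end{proof}

By Theorem~\ref{thm:span}, some $\ell\in\cL$ satisfies $\dim\cV_\ell\ge\prod_{q\mid M}(q-4p)/(4p^2)$. At least this many of the sequences $\Theta(\psi;\ell M)$ are non-zero. Together with Lemma~\ref{lem:good}, this proves the first assertion of Theorem~\ref{thmB}.

It remains to count the characters as $M$ varies. Let $\cM$ be the set of square-free positive integers satisfying \eqref{eq:M}, and put $\varrho=1/(p-1)$. Consider the two multiplicative functions supported on $\cM$ with values $1$ and $\prod_{q\mid M}(1-4p/q)$. Both take values in $[0,1]$ and have mean $1-\varrho$ on the primes. By Wirsing's theorem \cite{Wi} and Mertens' theorem for arithmetic progressions, the sum of each up to $Y$ is asymptotic to a positive multiple of $Y/(\log Y)^\varrho$. By partial summation, the number of pairs $(M,\psi)$ obtained above with $M\le Y$ is at least $CY^2/(\log Y)^\varrho$ for large $Y$, where $C>0$ depends only on $N$ and $p$.

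For such a pair, write $M=M'd$, where $M'$ is the prime-to-$D$ part of the conductor of $\psi$. The number of pairs with a given $d$ is at most
\[
\sum_{M'\in\cM,\ M'\le Y/d}DM'\ \ll\ \frac{Y^2}{d^2(\log(2Y/d))^\varrho}.
\]
Separating $d\le\sqrt Y$ from $d>\sqrt Y$, we see that the pairs with $d>R$ number
\[
O\Bigl(\frac{Y^2}{R(\log Y)^\varrho}+Y^{3/2}\Bigr).
\]
For a suitable fixed $R$ and all large $Y$, at least half of the pairs therefore have $d\le R$. A given $\psi$ occurs in at most $R$ of these, and its conductor is at most $DY$. Taking $Y=X/D$ completes the proof of Theorem~\ref{thmB}. \qed

\subsection{Proof of Theorem~\ref{thmA}}
Let $f$ be the newform attached to $E$. Since $E_1$ is an optimal quotient of $J_1(N)$, its N\'eron lattice equals $c_1$ times the lattice of periods of $2\pi if(z)\,dz$ on $X_1(N)$, where $c_1$ is the Manin constant. This constant is a unit at every prime whose square does not divide $N$ \cite[Theorem 1.1]{Ce}. As $p$ is odd, the real and imaginary N\'eron periods of $E_1$ satisfy \eqref{eq:norm}.

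We may therefore apply Theorem~\ref{thmB} with $\chi=1$ and with $\varepsilon$ the required parity. For a large prime $M\not\equiv1\pmod p$, it provides at least $(M-4p)/(4p^2)$ characters modulo $DM$ with $\mu=0$. This proves (1) with $c=1/(8p^2D)$. Part (2) is the last assertion of Theorem~\ref{thmB}, and the statement on Mazur--Tate elements is Lemma~\ref{lem:good}. \qed

\section{Examples and remarks}\label{sec:remarks}
\begin{example}[$X_0(11)$ at $p=5$, revisited]
The untwisted Mazur--Tate elements of $E=X_0(11)$ have the maximal $\lambda$-invariant $5^n-1$; see \cite{LPP}. By Theorem~\ref{thmA}, there are $\gg X^2/(\log X)^{1/4}$ even characters $\psi$, of conductor at most $X$ and prime to $55$, such that
\[
\mu(\theta_n(E,\psi))=\mu(L_p(E,\psi))=1\quad\text{and}\quad\lambda(\theta_n(E,\psi))=\lambda(L_p(E,\psi))
\]
for $n\gg0$. These twists behave as in the first case of the dichotomy of \cite{LPP}. More generally, for any $E$ and any even character supplied by Theorem~\ref{thmA}, we have $\mu(L_p(E,\psi))=\ord_p(\Omega^+_{E_1}/\Omega^+_E)$.
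\end{example}

\begin{remark}
When $a_p=0$, the Mazur--Tate elements of even and odd index are governed by Pollack's two signed $p$-adic $L$-functions \cite[Proposition 6.18]{Po}. Theorem~\ref{thmB}(b) thus bears on the conjecture that the signed $\mu$-invariants vanish \cite[Conjecture 6.3]{Po}. The set of characters we obtain may depend on $\nu$, just as it may depend on $\chi$.
\end{remark}

\begin{remark}
The condition $q\not\equiv1\pmod p$ is essential in our proof of Theorem~\ref{thm:span}. Without it, the group algebra $\FF[(\ZZ/\ell M\ZZ)^\times]$ is not semisimple, and the coefficients of a Mazur--Tate element could span a large space although all of its character values vanish modulo $\mm$. This condition is the only source of the power of $\log X$ in our results.
\end{remark}

\begin{remark}
An edge of determinant $\ell$ involves twists of conductor $\ell$. To apply Theorem~\ref{thm:rigid} to the untwisted $p$-adic $L$-function, one would like all the edges to be $\Gamma_0(N)$-translates of $(\infty,0)$. However, these translates form a forest, because $\mat1101$ and $\mat10N1$ generate a free group. This is why the auxiliary primes appear, and why our method does not reach Greenberg's conjecture for a given form.
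\end{remark}

\end{document}
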